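\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathcal X}\newcommand{\Q}{\mathcal Q}\newcommand{\hh}{\mathfrak h}
\newcommand{\g}{\gamma}\newcommand{\s}{\sigma}\newcommand{\kk}{\kappa}
\newcommand{\eps}{\varepsilon}\newcommand{\bt}{\mathbf t}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Thermalization for KdV and mKdV]{Thermalization and rigidity of invariant measures for the KdV and mKdV equations}
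\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q53, 37K10, 37A60, 82C05}
\keywords{Korteweg-de Vries equation, modified Korteweg-de Vries equation, invariant measures, generalized Gibbs ensembles, thermalization.}

\begin{abstract}
We study the Korteweg-de Vries equation (KdV) and the defocusing modified KdV equation on a circle of length $L$. The initial data are stationary Gaussian fields, which need not be small or close to equilibrium. We prove that the long-time averages of local observables along a single solution have a deterministic limit as $L\to\infty$. This limit is a generalized Gibbs ensemble, determined by the Lyapunov exponent of the Lax operator. The proof shows that the Haar measures of isospectral tori converge whenever they are tight and their Lyapunov exponents converge. It also gives a rigidity theorem on the line: for a prescribed almost sure Lyapunov exponent, at most one probability measure is invariant under all the commuting flows.
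\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the long-time statistics of real-valued solutions to the Korteweg-de Vries equation (KdV)
\begin{equation}\label{kdv}
\partial_tq=-\partial_x^3q+6q\,\partial_xq
\end{equation}
and the defocusing modified KdV equation (mKdV)
\begin{equation}\label{mkdv}
\partial_tr=-\partial_x^3r+6r^2\partial_xr
\end{equation}
on $\T_L=\R/L\Z$. These equations are globally well-posed in $H^{-1}(\T_L)$ and $L^2(\T_L)$, respectively \cite{KT1,KT2}. The Miura map $r\mapsto r'+r^2$ carries solutions of \eqref{mkdv} to solutions of \eqref{kdv}.

Many invariant measures are known. They include the Gibbs measures \cite{LRS,B}, measures built from higher conservation laws \cite{Zh}, and white noise \cite{QV}. Chapouto and Forlano \cite{CF} added a one-parameter family at fractional regularities. Their measures for mKdV have densities with respect to the Gaussian fields with power spectrum $\langle\xi\rangle^{-2s}$, $\frac12<s<1$. On the line, invariance is known for white noise \cite{KMV} and for the mKdV Gibbs measures and their Miura images \cite{FKV}. The recent preprint \cite{Mix} proves that the white noise flow is mixing.

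All of these results describe solutions in equilibrium. They leave two questions: how can the equilibria be classified, and which one is selected by data that are not in equilibrium? The answer proposed in physics is the generalized Gibbs ensemble hypothesis \cite{RDYO}, which is also central to Zakharov's integrable turbulence \cite{Za}. It says that, in large volume, the long-time statistics of local observables depend only on the conserved quantities per unit length. We prove this for the periodic equations \eqref{kdv} and \eqref{mkdv}.

Let $\X=H^{-1}_{\rm loc}(\R;\R)$ and $\Omega=\C\setminus\R$. We regard periodic distributions as elements of $\X$, and call a law on $\X$ \emph{stationary} if it is translation invariant. For $z\in\Omega$, let $\psi_+$ be the solution of $-\psi''+q\psi=z\psi$ that is square integrable at $+\infty$. The \emph{Lyapunov exponent} of $q$ is
\begin{equation}\label{lyap}
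\g_q(z)=-\lim_{x\to\infty}\frac1{2x}\log\int_x^\infty|\psi_+|^2 .
\end{equation}
This function collects the conserved quantities per unit length. By the Thouless formula, its Laplacian is a multiple of the density of states. A periodic potential $q$ lies on a compact isospectral torus, whose normalized Haar measure we denote by $\hh_q$; see Subsection~\ref{ss:per}.

Let $g(x;w)$ be the diagonal Green's function of $-\partial_x^2+q$ at $w\in\Omega$. As in \cite{KV}, we use it to generate the KdV hierarchy. Given $w_1,\dots,w_n$ in the upper half-plane $\C_+$, consider the system
\begin{equation}\label{flows}
\partial_{t_j}q=2\partial_xg(\,\cdot\,;w_j),\qquad \partial_{\bar t_j}q=2\partial_xg(\,\cdot\,;\bar w_j),\qquad \bt=(t_1,\dots,t_n)\in\C^n .
\end{equation}
We call a probability measure $\nu$ on $\X$ \emph{completely invariant} if every such system has a random solution $q\in C(\C^n;\X)$ that is jointly stationary in $(x,\bt)$ and has marginal law $\nu$. Uniqueness of solutions is not required.

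Our first result is an equivalence of ensembles.

\begin{theorem}[Limits of isospectral tori]\label{T:equiv}
Let $q_k\in H^{-1}(\T_{L_k})$, with arbitrary periods $L_k$. Suppose that $\g_{q_k}$ converges pointwise on $\Omega$ to a finite function $\g$, and that $(\hh_{q_k})$ is tight on $\X$. Then $\hh_{q_k}$ converges weakly to a completely invariant measure $\mu_\g$, which depends only on $\g$.

If $\sup_kL_k^{-1}\int_0^{L_k}q_k^2<\infty$, then tightness is automatic, and $\g=\int\g_q\,d\mu_\g(q)$.
\end{theorem}

We call $\mu_\g$ the \emph{generalized Gibbs ensemble} with exponent $\g$. Its correlations are determinantal:
\begin{equation}\label{detintro}
\det\Big[\frac1{z_i-w_j}\Big]\int\prod_{j=1}^n\frac{g(0;w_j)}{g(0;z_j)}\,d\mu_\g=\det\big[K(z_i,w_j)\big].
\end{equation}
The kernel $K$ solves a problem of potential theory that involves only $\g$. Section~\ref{S:gge} describes the whole law.

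We now turn to the dynamics. Let $S:\R\to(0,\infty)$ be even and continuous, with $S(\xi)\lesssim\langle\xi\rangle^{-1-\eps}$ for some $\eps>0$. For $L\ge1$, set
\begin{equation}\label{data}
f_L(x)=L^{-1/2}\sum_{\xi\in\frac{2\pi}L\Z}\sqrt{S(\xi)}\,G_\xi e^{i\xi x},
\end{equation}
where the $G_\xi$ are standard Gaussian variables, independent except for the relation $G_{-\xi}=\overline{G_\xi}$. As $L\to\infty$, $f_L$ converges in law to the stationary Gaussian field $f_\infty$ with power spectrum $S$.

\begin{theorem}[Thermalization]\label{T:therm}
\textup{(i)} Let $q_L$ solve KdV with initial data $f_L$, and let $\g$ be the almost sure Lyapunov exponent of $f_\infty$. Then $\mu_\g$ exists, and for every bounded continuous $F:\X\to\R$,
\begin{equation}\label{therm}
\lim_{L\to\infty}\lim_{T\to\infty}\frac1T\int_0^TF(q_L(t))\,dt=\int F\,d\mu_\g .
\end{equation}
The inner limit holds almost surely, and the outer one in probability.

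\textup{(ii)} Let $r_L$ solve mKdV with initial data $f_L$, and let $\g$ be the almost sure Lyapunov exponent of $f_\infty'+f_\infty^2$. There is a probability measure $\widetilde\mu_\g$ on $L^2_{\rm loc}(\R)$, depending only on $\g$, whose Miura image is $\mu_\g$. The limit \eqref{therm} holds for $r_L$ and $\widetilde\mu_\g$, with any bounded continuous $F$ on $L^2_{\rm loc}(\R)$.
\end{theorem}

The theorem covers the spectra $C\langle\xi\rangle^{-2s}$ for all $C>0$ and $s>\frac12$. Our next result classifies invariant measures directly on the line, without any assumption on entropy or absolute continuity.

\begin{theorem}[Rigidity]\label{T:rigid}
Given $\g:\Omega\to(0,\infty)$, there is at most one completely invariant probability measure $\nu$ such that $\g_q=\g$ for $\nu$-almost every $q$. It equals $\mu_\g$ whenever Theorem~\ref{T:equiv} provides that measure.
\end{theorem}

The periodic theory \cite{MT} and its extension to reflectionless potentials \cite{SY} obtain a distinguished invariant measure from a compact group of isospectral potentials. Theorem~\ref{T:rigid} needs no such group, and allows $\g$ to be positive on the spectrum.

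Finally, the known infinite-volume equilibria belong to the family $\mu_\g$. We call a periodic potential \emph{nonresonant} if its KdV frequencies are linearly independent over $\mathbb Q$.

\begin{corollary}\label{C:eq}
Let $P_L$ be stationary, KdV-invariant probability measures on $H^{-1}(\T_L)$, carried by nonresonant potentials. Suppose that $P_L\to P$ weakly on $\X$ and that $\sup_L\int\|q\|^2_{H^{-1}(0,1)}dP_L<\infty$. Then $P$ is a mixture of the measures $\mu_\g$. If $P$ is ergodic under translations, it equals one of them. In particular, white noise and the Miura images of the mKdV Gibbs measures on the line are of the form $\mu_\g$.
\end{corollary}

\begin{remark}
We take $T\to\infty$ first in \eqref{therm} and obtain no rate, so we make no claim about the opposite order of limits. Theorem~\ref{T:rigid} uses all the flows \eqref{flows}, whereas Theorem~\ref{T:therm} concerns \eqref{kdv} or \eqref{mkdv} alone. We neither prove nor need that the samples of every limit $\mu_\g$ have exponent $\g$ almost surely.
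\end{remark}

\begin{remark}
Averages over finite-gap tori were computed by Flaschka, Forest, and McLaughlin \cite{FFM}. Their large-genus limits were studied, under scaling hypotheses on the bands, in \cite{V,EKMV,El}; this is the origin of the spectral theory of soliton gases. Theorem~\ref{T:equiv} requires no such hypothesis and gives convergence of the full law of the field. For the Toda lattice, the different problem of the hydrodynamic limit is treated by Aggarwal and Nicoletti \cite{AN}.
\end{remark}

The proof rests on two observations. First, the conservation laws define closed one-forms in $(x,\bt)$, whose time components are bounded for \emph{every} potential. The mean of a wedge product of these forms is the wedge product of their means. Since their minors are Cauchy determinants, this expresses the entire law in terms of $K$. The factorization is an instance of the weak continuity of minors \cite{Ba}, and its $2\times2$ case is familiar in physics from \cite{Zam}. Identities of the shape \eqref{detintro} also occur in random matrix theory \cite{BOS}.

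Second, the Lyapunov exponent along each space-time ray is subharmonic in $z$, as in \cite{CS}. We show that these inequalities determine $K$ from $\g$. Formally, they say that the temporal exponent $u$ solves $\Delta u=(\Delta\g/\g)u$. This is the dispersion relation of \cite{El}, and it resembles the homogenized Dirichlet problem of \cite{CM}. Both observations survive weak limits.

Section~\ref{S:pre} collects the spectral theory that we need. Section~\ref{S:gge} characterizes the ensembles, and Section~\ref{S:inv} proves Theorems~\ref{T:equiv} and~\ref{T:rigid}. Sections~\ref{S:kdv} and~\ref{S:mkdv} treat thermalization for KdV and mKdV.

\section{Preliminaries}\label{S:pre}

\subsection{Notations}
We write $q\in\X$ as $q=\s'$ with $\s\in L^2_{\rm loc}$. The seminorms
\[
\|q\|_{H^{-1}(I)}=\min_{c\in\R}\|\s-c\|_{L^2(I)}
\]
make $\X$ a Polish space. Bounded subsets of $L^1_{\rm loc}$ are precompact in $\X$. The \emph{mean} of a periodic function is its average over a period.

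A locally integrable function is \emph{subharmonic} if its Laplacian is nonnegative. A nonnegative subharmonic function $f$ lies in $H^1_{\rm loc}$ and satisfies
\begin{equation}\label{sub}
\|f\|_{L^\infty(D(z,R/2))}\lesssim\Big(R^{-2}\int_{D(z,R)}f^{1/2}\Big)^2
\end{equation}
on discs in its domain; see \cite[Theorem 4.1]{HL}. Thus a bound $f\le M/|\Im z|$ improves locally to $f\lesssim M$. We also use Liouville's theorem: a bounded subharmonic function on the complement of a finite subset of $\C$ is constant.

A Herglotz function $f$, extended to $\Omega$ by reflection, satisfies
\begin{equation}\label{harnack}
\frac{|f(z)|}{|f(i)|},\ \frac{|\Im f(z)|}{\Im f(i)}\in\big[\Gamma(z)^{-1},\Gamma(z)\big],\qquad \Gamma(z)=C\,\frac{1+|z|^2}{|\Im z|},
\end{equation}
with an absolute constant $C$. This follows from Harnack's inequality and the integral representations of $f$ and $-1/f$.

\subsection{Weyl functions}
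With $\psi^{[1]}=\psi'-\s\psi$, the eigenvalue equation becomes
\begin{equation}\label{U}
\partial_x\Psi=U(z)\Psi,\qquad \Psi=\begin{pmatrix}\psi\\ \psi^{[1]}\end{pmatrix},\qquad
U(z)=\begin{pmatrix}\s&1\\-z-\s^2&-\s\end{pmatrix}.
\end{equation}
We use the standard Weyl theory for this system \cite{EGNT}. Its solutions satisfy
\begin{equation}\label{green}
\partial_x\Im(\bar\psi\psi^{[1]})=-\Im z\,|\psi|^2 .
\end{equation}
The scaling $(\s,z)\mapsto(\delta\s(\delta\,\cdot),\delta^2z)$ and perturbation from $\psi''=0$ show that, for an absolute $c_0>0$,
\begin{equation}\label{local}
\delta|\psi(0)|^2+\delta^3|\psi^{[1]}(0)|^2\lesssim\int_0^\delta|\psi|^2
\quad\text{if}\quad \delta^2|z|+\delta\|\s\|_{L^2(0,\delta)}^2\le c_0 .
\end{equation}

Let $\Q\subset\X$ be the Borel set of potentials that are limit point at both ends. Every stationary law is carried by $\Q$. Indeed, Poincar\'e recurrence almost surely gives $x_k\to+\infty$ and $c_k\in\R$ with $\s(\cdot+x_k)-c_k\to\s$ in $L^2_{\rm loc}$. By \eqref{local}, any solution in $L^2(0,\infty)$ then obeys
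\begin{equation}\label{decay}
(\psi,\psi^{[1]}+c_k\psi)(x_k)\to0 .
\end{equation}
Two such solutions therefore have zero Wronskian. The same argument applies at $-\infty$. For a jointly stationary field in $C(\C^n;\X)$, recurrence holds locally uniformly in $\bt$, so almost surely $q(\bt)\in\Q$ for all $\bt$.

For $q\in\Q$ and $z\in\Omega$, let $\psi_\pm$ be the solutions that are square integrable at $\pm\infty$, and put
\[
a=\frac{\psi_+^{[1]}}{\psi_+},\qquad b=\frac{\psi_-^{[1]}}{\psi_-},\qquad H=a-b=-\frac1g,\qquad \ell=a+b .
\]
Unless the context specifies a point, these are evaluated at $x=0$. The functions $a$, $-b$, and $H$ are Herglotz in $z$. Because the Weyl discs shrink to points, they are jointly continuous in $(x,z,\s)$, with the $L^2_{\rm loc}$ topology on $\s$. Since $\delta\s(\delta\,\cdot)\to0$ in $L^2_{\rm loc}$ as $\delta\to0$, scaling gives
\begin{equation}\label{asym}
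a(iy),\ -b(iy)=i\sqrt{iy}\,(1+o(1))\qquad\text{as }y\to+\infty .
\end{equation}
In particular, the integral representations of $a$ and $-b$ have no linear terms. Let $\rho_+$ and $\rho_-$ be their measures, and set
\[
\rho=\rho_++\rho_-,\qquad \tau=\rho_+-\rho_- .
\]
Adding a constant to $\s$ subtracts it from both $a$ and $b$. Hence $H$ and $\rho_\pm$ depend only on $q$. So do our basic observables,
\begin{equation}\label{AB}
\begin{aligned}
A_z(w)&=\frac{H(z)}{(z-w)H(w)},\\
B_z(w)&=\frac{\ell(z)-\ell(w)}{(z-w)H(w)}=\frac1{H(w)}\int\frac{\tau(dE)}{(E-z)(E-w)} .
\end{aligned}
\end{equation}
Both are bounded continuous functions on $\Q$. Indeed, \eqref{harnack} and $\int(1+E^2)^{-1}d\rho\le|H(i)|$ give
\begin{equation}\label{ABbd}
|A_z(w)|\le\frac{\Gamma(z)\Gamma(w)}{|z-w|},\qquad |B_z(w)|\le C(z,w).
\end{equation}

\begin{lemma}\label{L:inverse}
\textup{(i)} The pair $(H,\tau)$ determines $q\in\Q$.

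\textup{(ii)} Under a stationary law, $\rho_+$ and $\rho_-$ almost surely have no common atom.
\end{lemma}

\begin{proof}
(i) Choose $\s$ so that $\Re\ell(i)=0$. Then $(H,\tau)$ determines $a$ and $b$. Let $\mathbf e(x)\in\R^2$ be the first row of the fundamental matrix of \eqref{U} at $z=0$. Variation of constants turns \eqref{U} into a canonical system with Hamiltonian $\mathbf e^{\mathsf T}\mathbf e$ and the same Weyl functions. De Branges' theorem \cite{dB} says that a Weyl function determines the Hamiltonian on its half-line up to reparametrization. Thus the direction of $\mathbf e$ is known as a function of $s=\int_0^x|\mathbf e|^2$. The Wronskian identity gives $\frac d{ds}\arg\mathbf e=|\mathbf e|^{-4}$, so we recover $|\mathbf e|$ and $x$. Finally, $\mathbf e''=q\mathbf e$ determines $q$, since $\mathbf e$ never vanishes.

(ii) A common atom gives an eigenfunction on $\R$ that vanishes at $0$. For each $q$ there are countably many eigenvalues, and each eigenfunction has countably many zeros. Stationarity and Fubini's theorem give the claim.
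\end{proof}

Following \cite{Ko}, we express $\g_q$ as a spatial average. By \eqref{green},
\begin{equation}\label{Lam}
\Lambda_z(q):=\frac{\Im z}{2\Im a(z)}=\frac{|\psi_+(0)|^2}{2\int_0^\infty|\psi_+|^2}.
\end{equation}
Thus \eqref{lyap} is the limiting average of $x\mapsto\Lambda_z(q(\cdot+x))$. From \eqref{local}, with $\s$ of mean zero on $(0,\delta)$, and from \eqref{asym}, we obtain
\begin{equation}\label{Lambd}
\Lambda_z\lesssim_z1+\min\big(\|q\|^2_{H^{-1}(0,1)},\|q\|_{L^2(0,1)}^{2/3}\big),\qquad \lim_{y\to\infty}\Lambda_{iy}=\infty .
\end{equation}

We call $\g:\Omega\to(0,\infty)$ \emph{admissible} if it is continuous and nonconstant. Suppose that the samples of a stationary law almost surely have the same finite exponent $\g$. Then $\g(z)=\E\Lambda_z$ by Birkhoff's theorem, and $\g$ is admissible by \eqref{harnack}, \eqref{Lambd}, and Fatou's lemma.

\subsection{The commuting flows}
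We write $\partial_{w_j}=\partial_{t_j}$ and $\partial_{\bar w_j}=\partial_{\bar t_j}$ for the derivatives along the flows \eqref{flows}. Let $W=\{w_j,\bar w_j\}_{j\le n}$.

\begin{lemma}\label{L:flow}
Almost every sample of a jointly stationary solution of \eqref{flows} has the following properties.

\textup{(i)} For $z\in\Omega$ and $w\in W$, we have $\partial_w\log H(z)=-B_z(w)$.

\textup{(ii)} For $z\in\Omega\setminus W$, there is $h_z\in C^1(\R\times\C^n)$ with
\[
h_z(0,0)=0,\qquad \partial_xh_z=H(z),\qquad \partial_wh_z=A_z(w)\quad(w\in W).
\]

\textup{(iii)} Let $P=(x,\zeta e_j)$, where $\zeta\in\C$ and $e_j$ is a coordinate vector. Then
\[
\Theta_P(z)=\frac{e^{h_z(P)}-2+e^{-h_z(P)}}{H(0,0;z)\,H(P;z)}
\]
extends holomorphically to $\C\setminus\{w_j,\bar w_j\}$.
\end{lemma}

\begin{proof}
Define
\[
M(w)=\frac1{H}\begin{pmatrix}-\ell/2&1\\-ab&\ell/2\end{pmatrix}(w),\qquad
V_w(z)=\frac{M(w)}{z-w}+\begin{pmatrix}0&0\\M_{12}(w)&0\end{pmatrix}.
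\]
The matrix $M(w)$ has eigenvectors $\Psi_\pm(w)$ with eigenvalues $\pm\frac12$. Hence $\partial_xM=[U(w),M]$, and in particular $\partial_xM_{12}=2\s M_{12}-2M_{11}$. Since $M_{12}=-g$, it follows that
\begin{equation}\label{zc}
\partial_xV_w+[V_w,U(z)]=2g(w)\begin{pmatrix}1&0\\-2\s&-1\end{pmatrix}.
\end{equation}

Restrict the solution to a line $\bt=\bt_0+t\zeta e_j$, $t\in\R$, and write $w=w_j$. Choose the primitive so that $\partial_t\s=2\zeta g(w)+2\bar\zeta g(\bar w)$. With $V=\zeta V_w+\bar\zeta V_{\bar w}$, identity \eqref{zc} reads $\partial_tU=\partial_xV+[V,U]$. Duhamel's formula then shows that the fundamental matrix $Y$ of \eqref{U}, normalized at $x=0$, satisfies $\partial_tY=V(x)Y-YV(0)$. So the equations $\partial_x\Psi=U\Psi$ and $\partial_t\Psi=V\Psi$ have a common solution for any value of $\Psi(0,0)$. It is holomorphic in $z\notin\{w,\bar w\}$ if that value is independent of $z$.

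Suppose that this solution equals $\Psi_+$ at $t=0$. Take $x_k,c_k$ as in \eqref{decay}, with recurrence locally uniform in time. When computed with the primitive $\s-c_k$, the matrices $V(x_k,t)$ are bounded in $k$, locally uniformly in $t$. Hence \eqref{decay} holds at every time. It follows that $\Im(\bar\psi\psi^{[1]})(x_k)\to0$, and \eqref{green} shows that $\psi\in L^2(0,\infty)$ at every time. The same holds for $\Psi_-$.

Normalize these two solutions by $\psi_\pm(0,0)=1$. The first row of $\partial_t\Psi=V\Psi$ gives
\[
\partial_t\log(\psi_+\psi_-)=\zeta B_z(w)+\bar\zeta B_z(\bar w),\qquad
\partial_t\log\frac{\psi_+}{\psi_-}=\zeta A_z(w)+\bar\zeta A_z(\bar w).
\]
The Wronskian $\psi_+\psi_-H$ is constant, because $U$ and $V$ are traceless. This proves (i), the values $z\in W$ following by continuity.

Since $\partial_x\log(\psi_+/\psi_-)=H$, the $x$-equation in (ii) is compatible with each time equation. The time equations are compatible with one another because, by (i) and \eqref{AB},
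\[
\partial_{w'}A_z(w)=-\frac{H(z)}{H(w)H(w')}\int\frac{\tau(dE)}{(E-z)(E-w)(E-w')}
\]
is symmetric in $w,w'$. This proves (ii).

For (iii), take $\bt_0=0$. Then $\Theta_P$ is the square of $(\psi_+-\psi_-)(P)/H(0,0;z)$. That quotient is the first component of the common solution with $\Psi(0,0)=(0,1)^{\mathsf T}$.
\end{proof}

\subsection{Periodic potentials}\label{ss:per}
We use the following results from \cite{KP,KMT,KT1}, rescaled to period $L$.

There is a real-analytic diffeomorphism $q\mapsto(\widehat q(0),(\beta_\xi)_{\xi\in\frac{2\pi}L\mathbb N})$ from $H^{-1}(\T_L)$ onto the product of $\R$ and a weighted complex $\ell^2$ space. On $L^2$ potentials of given mean, it is symplectic. Fixing the mean and every $|\beta_\xi|$ defines a compact torus $\mathcal T_q$. The spectrum, the function $\g_q$, and the $L^2$ norm are constant on it. KdV rotates each $\beta_\xi$ with a frequency $\omega_\xi$ that is constant on the tori and real-analytic on $H^{-1}(\T_L)$. In terms of normalized Fourier coefficients,
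\begin{equation}\label{freq}
\omega_\xi(q)=\xi^3+6\xi\,\widehat q(0)-6\xi^{-1}|\widehat q(\xi)|^2+O(\|q\|_{L^2}^3)\qquad\text{as }q\to0 .
\end{equation}

We define $\hh_q$ by making the arguments of the $\beta_\xi$ independent and uniform. Both $\hh_q$ and the positive harmonic function $\g_q$ depend continuously on $q\in H^{-1}(\T_L)$.

For $q\in L^2(\T_L)$, the Floquet exponent at $w$ is constant on the tori, and its gradient is a multiple of $g(\,\cdot\,;w)$ \cite{JM}. The Hamiltonian flows of its real and imaginary parts therefore rotate the $\beta_\xi$, as do translations. Consequently, $\hh_q$ is completely invariant for such $q$.

\section{Characterization of the ensembles}\label{S:gge}

For a probability measure $\nu$ on $\Q$, define
\[
K(z,w)=\E_\nu A_z(w),\qquad u_{w,\zeta}(z)=\Re\big[\zeta K(z,w)+\bar\zeta K(z,\bar w)\big].
\]

\begin{definition}\label{D:ens}
Let $\g$ be admissible. A stationary law $\nu$ is a \emph{$\g$-ensemble} if it has the following two properties.

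(a) For all $w\in\C_+$, $\zeta\in\C$, and $c\in\R$, the function $|u_{w,\zeta}-c\g|$ is subharmonic on $\C\setminus\{w,\bar w\}$.

(b) Let $z_1,\dots,z_n,w_1,\dots,w_n\in\Omega$ be distinct. Let $D_k$ be the determinant whose $i$th row is $(B_{z_i}(w_j))_j$ for $i\le k$ and $(A_{z_i}(w_j))_j$ for $i>k$. Then
\[
\E_\nu D_0=\det[K(z_i,w_j)],\qquad \E_\nu D_k=0\quad(1\le k\le n).
\]
\end{definition}

The domain in (a) contains the real axis. We first show that this condition determines the kernel.

\begin{lemma}\label{L:K}
Fix $w\in\C_+$. If two laws on $\Q$ satisfy \textup{(a)} for this $w$ and the same admissible $\g$, then they have the same $K(\,\cdot\,,w)$ and $K(\,\cdot\,,\bar w)$.
\end{lemma}

\begin{proof}
Fix $\zeta$, let $u_1,u_2$ be the two functions $u_{w,\zeta}$, and set $O=\C\setminus\{w,\bar w\}$.

\emph{Step 1: Regularity.} Taking $c=0$ and $c\to\infty$ in (a), we see that $|u_i|$ and $\g$ are subharmonic. Hence they belong to $H^1_{\rm loc}(O)$. Off the real axis, $u_i$ is smooth on $O$ and $|\nabla u_i|=|\nabla|u_i||$ almost everywhere. Since $u_i(\bar z)=u_i(z)$, it follows that $u_i\in H^1_{\rm loc}(O)$.

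For large $|z|$, \eqref{ABbd} gives $|u_i|\lesssim|z|/|\Im z|$. Applying \eqref{sub} with $R=|z|/2$, we find that $u_i$ is bounded near infinity. The functions $u_1$ and $u_2$ have the same polar parts at $w$ and $\bar w$. Therefore $D=u_1-u_2$ is bounded on $O$.

\emph{Step 2: The quotients $u_i/\g$ are locally bounded on $O$.} Suppose that $v\in H^1_{\rm loc}(O)$ and that $|v|$ is subharmonic. If $\eta\in H^1$ is nonnegative, compactly supported in $O$, and zero almost everywhere on $\{v\le0\}$, then
\begin{equation}\label{test}
\int\nabla v\cdot\nabla\eta=\int\nabla|v|\cdot\nabla\eta\le0 .
\end{equation}
Taking $\eta=\varphi v_+$ with $0\le\varphi\in C_c^\infty(O)$ shows that $v_+^2$ is subharmonic.

For large $c$, the function $(\pm u_i-c\g)_+^2$ vanishes on two given small annuli around $w$ and $\bar w$. Redefine it to be zero inside them. The result is bounded and subharmonic on $\C$, so it vanishes. Hence $|u_i|\le c\g$ outside the annuli.

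\emph{Step 3: Comparison.} Fix $\varphi$ as above and $\eps>0$. Let $(\chi_k)$ be a smooth, locally finite partition of unity on $\R$, with $\chi_k$ supported in an interval $(c_k-\eps,c_k)$. Put
\[
\eta_k=\varphi\,(D-\eps\g)_+\,\chi_k(u_2/\g).
\]
By Step 2, only finitely many $\eta_k$ are nonzero. The factor multiplying $\varphi$ is a homogeneous Lipschitz function of $(u_1,u_2,\g)$ on the cone $|u_1|,|u_2|\le c\g$. Thus $\eta_k\in H^1$.

Where $\eta_k>0$, we have $u_2<c_k\g<u_1$. Apply \eqref{test} to $v=u_1-c_k\g$ and to $v=c_k\g-u_2$, add the results, and sum over $k$. This gives
\[
\int\nabla D\cdot\nabla\big(\varphi(D-\eps\g)_+\big)\le0 .
\]
Letting $\eps\to0$, we conclude that $D_+^2$ is subharmonic on $O$. It is bounded, so it is constant.

The same argument applies with $u_2+\delta\g$ in place of $u_2$. Thus $(D-\delta\g)_+$ is constant for every $\delta\ge0$. If $D_+$ were a positive constant, a small $\delta$ would force $\g$ to be constant. Hence $D\le0$, and by symmetry $D=0$.

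\emph{Step 4: Recovering $K$.} Let $\widetilde K$ be the difference of the kernels. The holomorphic function $\zeta\widetilde K(z,w)+\bar\zeta\widetilde K(z,\bar w)$ has zero real part, so it is constant on each half-plane. It tends to zero as $z\to\pm i\infty$, by \eqref{asym}, \eqref{ABbd}, and dominated convergence. Since $\zeta$ is arbitrary, the lemma follows.
\end{proof}

\begin{proposition}\label{P:unique}
There is at most one $\g$-ensemble. Under it, and conditionally on $H$, the measures $\rho_\pm$ share the continuous part of $\rho$ equally, and each atom of $\rho$ is assigned to one of them by an independent fair coin.
\end{proposition}

\begin{proof}
Lemma~\ref{L:K} determines $K$. Write $\mathcal C(z;w)=\det[(z_i-w_j)^{-1}]$ for the Cauchy determinant, which is nonzero at distinct points. Then
\[
D_0=\mathcal C(z;w)\prod_{j=1}^n\frac{H(z_j)}{H(w_j)} .
\]
Property (b) therefore determines the expectation of each such product. By continuity, this remains true when some points coincide. The products span an algebra $\mathcal A$ of bounded functions that is closed under conjugation. By \eqref{asym}, $\mathcal A$ generates the same $\sigma$-algebra as $H$. The monotone class theorem shows that the law of $H$ is determined.

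For $k\ge1$, expand the first $k$ rows of $D_k$ using \eqref{AB}. With $\Phi=\prod_{i>k}H(z_i)/\prod_{j\le n}H(w_j)$, property (b) becomes
\[
\int_{\R^k}\frac{\mathcal C(E_1,\dots,E_k,z_{k+1},\dots,z_n;w)}{\prod_{i\le k}(E_i-z_i)}\;\E\big[\Phi\,\tau^{\otimes k}(dE)\big]=0 .
\]
The integral converges absolutely, because the integrand is $O(\prod_i\langle E_i\rangle^{-2})$ and $|\Phi|\lesssim|H(i)|^{-k}$. Stieltjes inversion in $z_1,\dots,z_k$ shows that the measure $\mathcal C\cdot\E[\Phi\,\tau^{\otimes k}]$ vanishes. Hence $\E[\Phi\,\tau^{\otimes k}]$ vanishes on the set where the $E_i$ are distinct.

By continuity in the remaining points, we obtain
\[
\E\big[G\,H(i)^{-k}\,\tau(J_1)\cdots\tau(J_k)\big]=0
\]
for all $G\in\mathcal A$ and all disjoint bounded intervals $J_1,\dots,J_k$. Take a regular conditional law given $H$, and use intervals with rational endpoints. Almost surely, for every $k\ge1$,
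\begin{equation}\label{off}
\E[\tau^{\otimes k}\mid H]=0\quad\text{on }\{E\in\R^k:E_i\ne E_j\text{ for }i\ne j\}.
\end{equation}

Given $H$, the measure $\rho$ is fixed and $|\tau|\le\rho$. If a bounded Borel set $J$ contains no atom of $\rho$, then the diagonal of $J\times J$ is $\rho\otimes\rho$-null. So \eqref{off} gives $\E[\tau(J)^2\mid H]=0$, and $\tau$ has no continuous part.

At each atom $E$ of $\rho$, Lemma~\ref{L:inverse}(ii) gives $\tau(\{E\})=\pm\rho(\{E\})$. By \eqref{off}, every product of distinct signs has conditional mean zero. The signs are therefore independent and fair.

This determines the law of $(H,\tau)$. By Lemma~\ref{L:inverse}(i), $q\mapsto(H,\tau)$ is a Borel injection between standard Borel spaces, so the law of $q$ is determined too.
\end{proof}

\section{Invariance and rigidity}\label{S:inv}

\begin{proposition}\label{P:inv}
Let $\nu$ be completely invariant, and suppose that its samples almost surely have the same finite exponent $\g$. Then $\nu$ is a $\g$-ensemble.
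\end{proposition}

\begin{proof}
Fix finitely many points of $\C_+$ and a stationary solution of \eqref{flows} with marginal $\nu$. We verify (a) and (b) for $w$-variables in the corresponding set $W$.

It suffices to treat solutions that are ergodic under the joint shifts in $(x,\bt)$. Indeed, almost every ergodic component has exponent $\g$. Once (a) is known for the components, Lemma~\ref{L:K} shows that they share the same $K(\,\cdot\,,w)$ for $w\in W$. Both properties then pass to the mixture. By continuity, we may also assume that the $z$-variables lie outside $W$.

\emph{Step 1: Linear growth of $h_z$.} Fix $\bt$. By \eqref{ABbd} and Birkhoff's theorem, $\lambda^{-1}h_z(0,\lambda\bt)$ converges almost surely as $\lambda\to\infty$. Shifting the field by $P$ changes $h_z(0,\lambda\bt)$ by
\[
\big[h_z(P+(0,\lambda\bt))-h_z(0,\lambda\bt)\big]-h_z(P).
\]
Each of these two terms has a law independent of $\lambda$. The limit is therefore shift invariant, and so equals its mean:
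\begin{equation}\label{lln}
\lambda^{-1}h_z(0,\lambda\bt)\to\sum_j\big[t_jK(z,w_j)+\bar t_jK(z,\bar w_j)\big].
\end{equation}
Likewise, $\lambda^{-1}\log H(0,\lambda\bt;z)$ converges almost surely by Lemma~\ref{L:flow}(i), and stationarity forces its limit to be zero. Both rescaled families are uniformly Lipschitz in $\bt$, so the convergence is almost surely locally uniform.

\emph{Step 2: Property \textup{(b)}.} Minors of the gradient are weak-$*$ continuous along uniformly Lipschitz, locally uniformly convergent sequences \cite{Ba}. By Lemma~\ref{L:flow}, $D_k$ evaluated at $\lambda\bt$ is a linear combination of such minors for the map with components
\[
-\lambda^{-1}\log H(0,\lambda\bt;z_i)\quad(i\le k),\qquad \lambda^{-1}h_{z_i}(0,\lambda\bt)\quad(i>k).
\]
By Step 1, it converges weak-$*$ to $\det[K(z_i,w_j)]$ if $k=0$, and to zero otherwise. Integrate against a test function and take expectations. Stationarity and bounded convergence give (b).

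\emph{Step 3: Property \textup{(a)}.} At $\bt=0$, constancy of the Wronskian and \eqref{Lam} give
\begin{equation}\label{hx}
\Re h_z(x,0)=-2\int_0^x\Lambda_z(q(\cdot+y))\,dy+\Big[\log\frac{|H(y;z)|}{|\Im a(y;z)|}\Big]_{y=0}^{y=x}.
\end{equation}
Hence $x^{-1}\Re h_z(x,0)\to-2\g(z)$ in probability as $|x|\to\infty$.

Let $P=(c/2,\zeta e_j)$ and $w=w_j$. We reach $\lambda P$ by moving first in space and then in time. Together with \eqref{lln} and stationarity, this yields
\[
\lambda^{-1}\Re h_z(\lambda P)\to u_{w,\zeta}(z)-c\g(z)\quad\text{in probability}.
\]
By Lemma~\ref{L:flow}(iii), $F_\lambda=\lambda^{-1}\log^+|\Theta_{\lambda P}|$ is subharmonic on $O=\C\setminus\{w,\bar w\}$. Moreover,
\[
\big|\lambda F_\lambda(z)-|\Re h_z(\lambda P)|\big|\le C+\big|\log|H(0,0;z)H(\lambda P;z)|\big| .
\]
Thus $F_\lambda(z)\to|u_{w,\zeta}(z)-c\g(z)|$ in probability, for almost every $z$.

On each compact subset of $O$, the bounds \eqref{harnack} and \eqref{ABbd}, together with \eqref{hx}, give $F_\lambda(z)\le M_\lambda/|\Im z|$. Here $(M_\lambda)_{\lambda\ge1}$ is a tight family of random variables: it involves only a spatial average of $\Lambda_i$ and the values of $\log|H(i)|$ and $\log\Im a(i)$ at three points. By \eqref{sub}, the local suprema of $F_\lambda$ are tight as well. The convergence therefore holds in $L^1_{\rm loc}(O)$, in probability. So the limit is subharmonic, which is (a).
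\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:equiv}]
Pass to a subsequence along which $\hh_{q_k}\to\nu$. By the continuity noted in Subsection~\ref{ss:per}, we may replace $q_k$ by nearby $L^2$ potentials without changing $\nu$ or $\g$. Proposition~\ref{P:inv} then shows that $\hh_{q_k}$ is a $\g_{q_k}$-ensemble.

The measure $\nu$ is stationary, hence carried by $\Q$. The function $\g$ is harmonic on $\Omega$, and $\g(z)\ge\E_\nu\Lambda_z$ by Fatou's lemma. So $\g$ is admissible, by \eqref{Lambd}.

Since $A$ and $B$ are bounded and continuous on $\Q$, the kernels converge and (b) passes to the limit. The subharmonic functions in (a) converge off the real axis. They are locally bounded by $C/|\Im z|$, uniformly in $k$, by \eqref{ABbd} and Harnack's inequality. By \eqref{sub} they converge in $L^1_{\rm loc}$, so (a) also passes to the limit.

Thus every limit point is the unique $\g$-ensemble of Proposition~\ref{P:unique}. We denote it by $\mu_\g$.

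To prove complete invariance, consider the stationary solutions of \eqref{flows} with marginals $\hh_{q_k}$. Lemma~\ref{L:flow}(i) and \eqref{ABbd} give
\[
|g(x,\bt;w)|\le e^{C|\bt|}\,|g(x,0;w)|\qquad(w\in W).
\]
The laws of $g(\,\cdot\,,0;w)$ converge in $C(\R)$, so the local Lipschitz constants of $\bt\mapsto q(\bt)$ are tight. By the Arzel\`a--Ascoli criterion, the solutions are tight in $C(\C^n;\X)$. Any limit is jointly stationary with marginal $\mu_\g$. It solves \eqref{flows} because $g$ is continuous on $\Q$.

Finally, suppose that the mean squares of the $q_k$ are bounded. Then $\int\|q\|_{L^2(I)}^2\,d\hh_{q_k}\le C|I|$ for every interval $I$, which gives tightness. By \eqref{Lambd}, $\Lambda_z$ is uniformly integrable. Hence $\g(z)=\int\Lambda_z\,d\mu_\g=\int\g_q(z)\,d\mu_\g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:rigid}]
By Proposition~\ref{P:inv}, any such $\nu$ is a $\g$-ensemble. Proposition~\ref{P:unique} gives both assertions.
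\end{proof}

\section{Thermalization for KdV}\label{S:kdv}

If $q\in H^{-1}(\T_L)$ is nonresonant, the Kronecker--Weyl theorem gives
\begin{equation}\label{weyl}
\lim_{T\to\infty}\frac1T\int_0^TF(q(t))\,dt=\int F\,d\hh_q\qquad\text{for all }F\in C(\X).
\end{equation}
Almost sure nonresonance follows from analyticity by a familiar argument; compare \cite{KuP}.

\begin{lemma}\label{L:nonres}
Let $f$ be a real random series with independent, nondegenerate Gaussian coefficients in the trigonometric basis. If $f\in H^{-1}(\T_L)$ almost surely, then $f$ is almost surely nonresonant. If $f\in L^2(\T_L)$ almost surely, the same holds for $f'+f^2$.
\end{lemma}

\begin{proof}
Let $(k_\xi)$ be a nonzero, finitely supported sequence of integers. By \eqref{freq}, $k\cdot\omega(f)$ is not identically zero.

Neither is $k\cdot\omega(f'+f^2)$. For $f=\eps\cos\eta x$, the coefficient of $\eps^2$ is
\[
3\sum_\xi\xi k_\xi-\tfrac32\eta k_\eta .
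\]
If this vanished for every frequency $\eta$, a large $\eta$ would give $\sum\xi k_\xi=0$, and then $k=0$.

Let $\mathcal R$ be either of these analytic functions, and let $E_N$ be the span of the first $N$ basis vectors. For every $f$, the union of the spaces $f+E_N$ is dense. So $\mathcal R$ is not identically zero on one of them, and its zero set there is Lebesgue null. Fubini's theorem, applied for each $N$, gives $\mathcal R(f)\ne0$ almost surely. There are only countably many $k$.
\end{proof}

Write $\E\hh_{q}$ for the mean of the random measure $\hh_q$.

\begin{proposition}\label{P:random}
Let $q_L\in H^{-1}(\T_L)$ be stationary random potentials converging in law on $\X$ to an ergodic potential $q_\infty$. Suppose that $\Lambda_i(q_L)$ is uniformly integrable and that the measures $\E\hh_{q_L}$ are tight. Then $q_\infty$ has a finite almost sure exponent $\g$, the measure $\mu_\g$ exists, and $\hh_{q_L}\to\mu_\g$ in probability.
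\end{proposition}

\begin{proof}
By \eqref{harnack}, each $\Lambda_z(q_L)$ is uniformly integrable, so $\g(z)=\E\Lambda_z(q_\infty)$ is finite. Since $\g_{q_L}(z)$ is the mean of $\Lambda_z$ over a period, Jensen's inequality and stationarity give
\[
\E|\g_{q_L}(z)-\g(z)|\le\E\Big|\frac1X\int_0^X\Lambda_z(q_L(\cdot+x))\,dx-\g(z)\Big|
\]
for every $X>0$. Let $L\to\infty$ and then $X\to\infty$. By ergodicity, $\g_{q_L}(z)\to\g(z)$ in probability.

Tightness of $\E\hh_{q_L}$ implies tightness of the random measures $\hh_{q_L}$. Let $\mathcal Z$ be the closure of the set of pairs $(\hh_q,\g_q)$ with $q$ periodic, for weak convergence in the first entry and locally uniform convergence in the second. By Theorem~\ref{T:equiv}, every element of $\mathcal Z$ has the form $(\mu_{\g'},\g')$. Any limit law of $(\hh_{q_L},\g_{q_L})$ is carried by $\mathcal Z$, and its second entry is $\g$. It is therefore the point mass at $(\mu_\g,\g)$.
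\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:therm}\,\textup{(i)}]
The covariances of $f_L$ converge, being Riemann sums. By Kolmogorov's criterion, some H\"older norm of $f_L$ on $[0,1]$ has all moments bounded uniformly in $L$. Hence $f_L\to f_\infty$ in law on $C(\R)$. The Gaussian field $f_\infty$ is ergodic because its covariance tends to zero at infinity.

Uniform integrability of $\Lambda_i(f_L)$ follows from \eqref{Lambd}. Since the $L^2$ norm is constant on each torus,
\[
\E\int\|q\|^2_{L^2(I)}\,d\hh_{f_L}(q)=|I|\,\E f_L(0)^2\lesssim|I| .
\]
Thus $\E\hh_{f_L}$ is tight. Proposition~\ref{P:random}, Lemma~\ref{L:nonres}, and \eqref{weyl} now give \eqref{therm}.
\end{proof}

The same proof applies to any stationary periodic data that have bounded second moments, converge in law to an ergodic field, and are almost surely nonresonant.

\begin{proof}[Proof of Corollary~\ref{C:eq}]
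Invariance and \eqref{weyl} give $P_L=\int\hh_q\,dP_L(q)$. By \eqref{Lambd}, $\int\g_q(i)\,dP_L$ is bounded. Hence the laws of $(\hh_q,\g_q)$ under $P_L$ are tight, and their limit points are carried by $\mathcal Z$. This represents $P$ as a mixture of the $\mu_\g$. An ergodic $P$ is an extreme point of the stationary laws, so it equals one of them.

For the two examples, periodic invariance is proved in \cite{QV,B,FKV}. Convergence, ergodicity, and the moment bound are immediate for white noise, and are proved for the Gibbs measures in \cite[Section 2]{FKV}. Nonresonance follows from Lemma~\ref{L:nonres}, since the periodic Gibbs measures have densities with respect to Gaussian measures.
\end{proof}

\section{On the defocusing mKdV}\label{S:mkdv}

For $r\in L^2(\T_L)$ and $q=r'+r^2$, the operator $-\partial_x^2+q$ is nonnegative. The Weyl functions and $\g_q$ therefore extend to $z=-\kk^2$, $\kk>0$. Put
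\[
p_\kk(q)=\psi_-'/\psi_-=\s+b(\,\cdot\,;-\kk^2)\in L^2_{\rm loc}.
\]
This map is continuous on the relatively closed subset of $\Q$ where the operator is nonnegative. Indeed, $\rho_-$ is then supported in $[0,\infty)$, and Vitali's theorem applies.

The vector $Y=(\psi_-,(\psi_-'-r\psi_-)/\kk)^{\mathsf T}$ solves
\begin{equation}\label{dirac}
Y'=\begin{pmatrix}r&\kk\\ \kk&-r\end{pmatrix}Y .
\end{equation}
Since $(Y_1Y_2)'=\kk|Y|^2$ and $Y$ decays at $-\infty$, we may write $Y_2/Y_1=e^\vartheta$. Thus
\begin{equation}\label{ric}
p_\kk=r+\kk e^\vartheta,\qquad \vartheta'=-2\kk\sinh\vartheta-2r,\qquad p_\kk'+p_\kk^2=q+\kk^2 .
\end{equation}
The means of $p_\kk$ and $p_\kk^2$ are $\g_q(-\kk^2)$ and $\widehat q(0)+\kk^2$. Both are constant on $\mathcal T_q$.

We also need a compactness fact. If a family of functions $r$ is bounded in $L^2_{\rm loc}$ and its Miura image is precompact in $\X$, then the family is precompact in $L^2_{\rm loc}$. Indeed, the functions $r^2$ are bounded in $L^1_{\rm loc}$, so the derivatives $r'$ are precompact in $\X$.

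\begin{proof}[Proof of Theorem~\ref{T:therm}\,\textup{(ii)}]
Let $r=f_L$ and $q_L=r'+r^2$.

\emph{Step 1: Time averages.} The Miura map is injective on periodic functions of given mean. Indeed, the difference $d$ of two preimages $r_1,r_2$ solves $d'+(r_1+r_2)d=0$, so it has constant sign and mean zero.

Consider the preimages of $\mathcal T_{q_L}$ that have the same mean as $r$. Their mean square is $\widehat{q_L}(0)$, so they form a compact set, which is invariant under mKdV and translations. Its Miura image contains the KdV orbit of $q_L$. That orbit is almost surely dense in $\mathcal T_{q_L}$, by Lemma~\ref{L:nonres}. The Miura map is therefore a homeomorphism between the two sets. By \eqref{weyl}, the time averages of the mKdV solution are given by the lift $\widetilde\hh_L$ of $\hh_{q_L}$, which is stationary.

\emph{Step 2: Tightness.} Let $\kk\ge1$, $\delta=\kk^{-1/2}$, and $M=\sup_{[-\delta,0]}(-r)$. Put $\chi=\vartheta-\operatorname{arsinh}(M/\kk)$. By \eqref{ric}, we have $\chi'\le-4\kk\sinh(\chi/2)$ wherever $\chi>0$ in $[-\delta,0]$. Hence
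\[
\tanh(\chi(0)/4)\le e^{-2\kk\delta}.
\]
There is a matching lower bound for $\vartheta(0)$ in terms of $\inf_{[-\delta,0]}(-r)$. Since $\kk e^{\operatorname{arsinh}(M/\kk)}=M+\sqrt{M^2+\kk^2}$, the function $v=p_\kk-\kk$ satisfies
\[
|v(0)|\le\operatorname*{osc}_{[-\delta,0]}r+C\kk^{-1}\Big(1+\sup_{[-1,0]}r^2\Big).
\]
The uniform H\"older bounds on $f_L$ give $\sup_L\E v(0)^2\to0$ as $\kk\to\infty$.

The mean of $v^2$ is constant on each torus, so the same bound holds under $\E\hh_{q_L}$. By \eqref{ric},
\[
q=(v'+v^2)+2\kk v .
\]
For large $\kk$, with high probability and uniformly in $L$, the first term is small in $\X$ and the second lies in a fixed compact set. Hence $\E\hh_{q_L}$ is tight.

The other hypotheses of Proposition~\ref{P:random} hold as in part (i). So $\hh_{q_L}\to\mu_\g$ in probability. Conservation of the $L^2$ norm and the compactness fact above show that $\E\widetilde\hh_L$ is tight on $L^2_{\rm loc}$.

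\emph{Step 3: Inverting the Miura map.} Let $R(x)=\int_0^xr$. Multiply $Y$ by $\operatorname{diag}(e^{-R},e^R)$ in \eqref{dirac} and apply Gronwall's inequality. This gives
\[
\log\frac{|Y(X)|}{|Y(0)|}\le|R(X)|+\kk\int_0^Xe^{2|R|}.
\]
For $X\le L$, the variable $R(X)$ is a centered Gaussian of variance at most $\|S\|_\infty X$. Averaging over the starting point and taking expectations, we get $\E\g_{q_L}(-\kk^2)\le CX^{-1/2}+C_X\kk$. Therefore
\begin{equation}\label{small}
\lim_{\kk\to0}\limsup_{L\to\infty}\E\g_{q_L}(-\kk^2)=0 .
\end{equation}

Under $\E\widetilde\hh_L$, the difference $p_\kk-r$ is nonnegative by \eqref{ric}. Its integral over a unit interval has expectation $\E\g_{q_L}(-\kk^2)$, since $f_L$ is centered. Let $d_{\rm BL}$ be the bounded Lipschitz metric on laws on $L^1_{\rm loc}$. It follows that
\[
\E\,d_{\rm BL}\big(\widetilde\hh_L,(p_\kk)_\#\hh_{q_L}\big)\lesssim\E\g_{q_L}(-\kk^2).
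\]
For fixed $\kk$, Step 2 gives $(p_\kk)_\#\hh_{q_L}\to(p_\kk)_\#\mu_\g$ in probability. By \eqref{small}, the limit
\[
\widetilde\mu_\g:=\lim_{\kk\to0}(p_\kk)_\#\mu_\g
\]
exists, and $\widetilde\hh_L\to\widetilde\mu_\g$ in probability. The tightness from Step 2 upgrades this to weak convergence on $L^2_{\rm loc}$. The Miura map is continuous on that space, so it sends $\widetilde\mu_\g$ to $\mu_\g$.
\end{proof}

\end{document}
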